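\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newcommand{\R}{{\mathbb R}}
\newcommand\cA{{\mathcal A}}
\newcommand\cC{{\mathcal C}}
\newcommand\cD{{\mathcal D}}
\newcommand\cU{{\mathcal U}}
\def\eps{\varepsilon}
\def\area{\operatorname{area}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newenvironment{proof}{\noindent {\bf Proof.}}{ \hfill $\Box$\\ }

\title{On oscillatory motions and lifetimes\\ in the collinear three-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Kolmogorov's conjecture that oscillatory motions have measure zero for the Newtonian three-body problem on a line, for an open set of masses: a heavy body at one end, and two light bodies of which the inner one is the heavier. Oscillatory motions do exist for these masses. Bounded motions have measure zero too, and the non-wandering set is nowhere dense. We treat the region where the outer body is far away as a horn attached to a hyperbolic billiard. The number of collisions between the light bodies then has exponential tails, whereas the lifetime of the triple has a tail of order $t^{-2/3}$.
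\end{abstract}

\section{Introduction}

Chazy's classification \cite{Chazy} of the final motions of three gravitating bodies has two classes in which nothing escapes. These are the \emph{bounded} motions and the \emph{oscillatory} motions, for which the size of the system satisfies $\liminf<\limsup=\infty$. The first oscillatory motions were found by Sitnikov \cite{Sit}, and Alekseev \cite{Al} and Moser \cite{Moser} described them by symbolic dynamics. They also occur in the collinear problem \cite{SX}, the restricted planar circular problem \cite{GMS} and the planar problem \cite{GMPS}.

These results construct particular invariant sets and give no upper bound on the whole class. The conjecture that the class has Lebesgue measure zero is attributed to Kolmogorov, see \cite{Al,GK}. One obstacle is the presence of homoclinic tangencies, which Gorodetski \& Kaloshin \cite{GK} used to obtain oscillatory sets of full Hausdorff dimension in two restricted problems. A related question, going back to Birkhoff and posed again by Herman \cite{Herman}, is whether the non-wandering set is nowhere dense in each energy level. To our knowledge, neither question has been answered for any Newtonian three-body problem that has oscillatory motions. In the collinear problem, the numerical study \cite{HM} finds a region of stable quasi-periodic motion for many masses, but not for all.

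Here we answer both questions for the collinear problem with planetary masses. The setting is as follows.
\begin{itemize}
\item A \emph{sun} of mass $1$ and two \emph{planets} of masses $\mu m_1$ and $\mu m_2$ move on a line under their mutual Newtonian attraction. We normalize $m_1+m_2=1$.
\item The planets lie on the same side of the sun, at distances $x\le y$. The inner one is the heavier: $m_1>m_2>0$.
\item \emph{Solar collisions} ($x=0<y$) and \emph{planetary collisions} ($0<x=y$) are regularized in the usual way, as elastic bounces. A solution stops at a triple collision.
\end{itemize}
A solution defined for all $t\ge0$ is bounded if $\sup_{t\ge 0} y<\infty$, and oscillatory if $\liminf y<\limsup y=\infty$. Otherwise $y\to\infty$, and we say that it \emph{escapes}. At non-negative energy all such solutions escape, by the Lagrange--Jacobi identity.

\begin{theorem}\label{thm:main}
Let $\frac12<m_1<1$. There is $\mu_0>0$, locally uniform in $m_1$, such that the following holds for $0<\mu<\mu_0$ on every level of negative energy.
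\begin{itemize}
\item[(a)] The bounded and oscillatory solutions form a set of Liouville measure zero.
\item[(b)] There are uncountably many oscillatory solutions.
\item[(c)] The non-wandering set is nowhere dense, and every periodic solution is hyperbolic.
\end{itemize}
\end{theorem}

Solutions that cannot be continued end in triple collision, and these have measure zero \cite{McG74}. Hence almost every solution escapes. Theorems~\ref{thm:map} and~\ref{thm:flow} below say how fast. The second of them gives the exponent $2/3$ that is predicted for the lifetimes of triple systems, see \cite{Shev}. We obtain no explicit value of $\mu_0$, and the planar and spatial cases of the conjecture are not addressed.

The method comes from Bruin's billiards with horns \cite{Bruin}. There an unbounded integrable end is regarded as a scatterer. The sign of its twist keeps the collision map hyperbolic, and the blow-up of the twist near the trajectory that never returns is compensated by expansion. The flow becomes a suspension with polynomial tails over a base with exponential tails.

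Our horn is the region where the outer planet is far away. A planet that enters it with Kepler energy $h<0$ comes back after a time $\approx|h|^{-3/2}$, during which the phase of the inner planet keeps turning. The trajectories that just fail to return are the parabolic ones. In place of the homogeneity strips of \cite{Bruin} we use a metric adapted to McGehee's scaling at infinity \cite{McG73}. The billiard to which the horn is attached is the limit $\mu=0$, a system of two falling balls. Its monotone quadratic form, and the role of the condition $m_1>m_2$, are due to Wojtkowski \cite{W1,W2}. The limit is singular near triple collision and at slow encounters of the planets. We show that solutions which do not break up stay away from both.

Section~\ref{sec:map} constructs the collision map and proves that it has exponential tails. Section~\ref{sec:flow} turns to the flow, and contains the proof of Theorem~\ref{thm:main} and the estimate of the lifetimes.
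\\[3mm]
\noindent{\bf Notation:}
The letters $c,C$ denote positive constants that may change from line to line, and $a\approx b$ means $cb\le a\le Cb$. Constants are independent of $\mu$ until $\mu$ is fixed after Proposition~\ref{prop:cones}. All choices are uniform for $m_1$ in a compact subset of $(\frac12,1)$.

\section{The collision map}\label{sec:map}

\subsection{Coordinates and the limit system}

Put $M=1+\mu$ and $\beta=\mu m_1/(1+\mu m_1)$, and let
$$
s=y-x,\qquad Z=m_1x+m_2y,\qquad R=y-\beta x=(1-\beta)y+\beta s .
$$
Both $(x,R)$ and $(s,Z)$ are Jacobi coordinates. Newton's equations read
\begin{align}
\ddot x&=-\frac{1+\mu m_1}{x^2}+\mu m_2\Big(\frac1{s^2}-\frac1{y^2}\Big),
&\ddot R&=-M\Big(\frac{1-\beta}{y^2}+\frac{\beta}{s^2}\Big),\label{eq:xR}\\
\ddot s&=-\frac{\mu}{s^2}+\frac1{x^2}-\frac1{y^2},
&\ddot Z&=-M\Big(\frac{m_1}{x^2}+\frac{m_2}{y^2}\Big).\label{eq:sZ}
\end{align}
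Define the Kepler energies
$$
h_1=\frac{\dot x^2}2-\frac{1+\mu m_1}{x},\qquad
h_2=\frac{\dot R^2}2-\frac MR,\qquad
k=\frac{\dot s^2}2-\frac\mu s .
$$
Regularization means that $R,\dot R,h_1$ are continuous at solar collisions, and $Z,\dot Z,k$ at planetary collisions. By convexity,
\begin{equation}\label{eq:concave}
\begin{aligned}
\ddot R&\le -R^{-2}&&\text{between planetary collisions,}\\
\ddot Z&\le -Z^{-2}&&\text{between solar collisions.}
\end{aligned}
\end{equation}
The total energy, divided by $\mu$, is $H=a_1h_1+a_2h_2+V$, where
$$
a_1=\frac{m_1}{1+\mu m_1},\qquad a_2=\frac{m_2(1+\mu m_1)}M,\qquad
V=\frac{m_2(1+\mu m_1)}R-\frac{m_2}y-\frac{\mu m_1m_2}s .
$$
Thus $V=0$ at solar collisions, and
\begin{equation}\label{eq:errors}
|V|\le C\mu/s,\qquad |\dot h_2|\le C\mu\, x\,|\dot R|/s^3 .
\end{equation}
Multiplying lengths by $a$ and times by $a^{3/2}$ divides all energies by $a$. So we work on the level $H=-1$, except in the next three lemmas.

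In the \emph{limit system} $\mu=0$, each planet obeys $\ddot x=-x^{-2}$ and the two collide elastically with masses $m_1,m_2$. If they meet with velocities $v_1>v_2$, the outer one leaves with velocity
\begin{equation}\label{eq:bounce}
v_2'=2m_1v_1-(m_1-m_2)v_2 .
\end{equation}

\begin{lemma}\label{lem:conv}
Consider a compact segment of a limit solution on which $y>0$ and on which $v_1\ne v_2$ at planetary collisions. For small $\mu$, nearby solutions have the same sequence of collisions. Their transition maps between transversal sections, which may include $\{x=0\}$, are smooth and converge with all derivatives as $\mu\to0$.
\end{lemma}

\begin{proof}
Away from collisions this is smooth dependence on parameters. On each side of a planetary collision, take $s$ as independent variable and $t,k,Z,\dot Z$ as unknowns. Here $k$ is close to $(v_1-v_2)^2/2>0$, and
$$
\frac{dt}{ds}=\pm(2k+2\mu/s)^{-1/2},\qquad \frac{dk}{ds}=x^{-2}-y^{-2}.
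$$
The equations for $Z$ and $\dot Z$ follow from \eqref{eq:sZ}. All right-hand sides, and all their derivatives in the unknowns, are bounded uniformly in $\mu$ and $s$, and they converge for each $s>0$. Dominated convergence and Gronwall's inequality give the claim. At a solar collision, argue in the same way with $x$ as independent variable and $t,h_1,R,\dot R$ as unknowns.
\end{proof}

Let $\Sigma$ be the set of solar collisions on the level $H=-1$. It is the half-plane with coordinates $R>0$ and $P=\dot R$, because $a_1h_1=-1-a_2h_2$ there. The \emph{collision map} $T=T_\mu$ sends a solar collision to the next one, if there is one. The piece of trajectory in between is a \emph{step}. The map $T$ is injective and preserves the area $dR\,dP$, which is a constant multiple of the restricted symplectic form. Time reversal $(R,P)\mapsto(R,-P)$ conjugates $T$ to $T^{-1}$.

\subsection{Confinement}

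\begin{lemma}\label{lem:escape}
Let $\eta\in(0,1)$, and let $\mu$ be small in terms of $\eta$. Suppose that a solution with $H\le0$ satisfies
$$
x\le(1-\eta)R,\qquad \dot R>0,\qquad Rh_2\ge\eta
$$
at some time. Then it has no later planetary collision, and $R\to\infty$.
\end{lemma}

\begin{proof}
Rescale so that $R=1$ at the given time. Let $\eta'\in(0,\eta)$, and consider the maximal interval on which $x<(1-\eta')R$ and $\dot R>0$. There $s\ge\eta'R$, so by \eqref{eq:errors} both $V$ and the total change of $h_2$ are $O(\mu)$. For $\mu$ small in terms of $\eta$ and $\eta'$ we get $h_2\ge\eta/2$ and $h_1\le-c\eta$. Hence $\dot R\ge\sqrt\eta$ and $x\le C/\eta$, with $c,C$ independent of $\eta'$. Moreover,
$$
\frac{d}{dt}\big(R^{3/2}-x^{3/2}\big)\ge\frac32\Big(\sqrt{2M}-\sqrt{2(1+\mu m_1)}\Big)\ge0 .
$$
So $R^{3/2}-x^{3/2}\ge\eta$, and therefore $(R/x)^{3/2}\ge1+\eta(\eta/C)^{3/2}$. If $\eta'$ is small in terms of $\eta$, this gives $x\le(1-2\eta')R$. The interval therefore never ends.
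\end{proof}

\begin{lemma}\label{lem:confine}
There is $\delta\in(0,1)$ such that, for small $\mu$, every point of $\Sigma$ with at least two planetary collisions both before and after it belongs to
$$
\cA=\{(R,P):\ R\ge\delta,\ RP^2\le4\}.
$$
\end{lemma}

\begin{proof}
If $RP^2>4$, then $Rh_2>\frac12$. Lemma~\ref{lem:escape} then applies in the time direction in which $P>0$, a contradiction.

Suppose that no $\delta$ works. Then there is a sequence of such points with $\mu\to0$ and $R\to0$. Reverse time if necessary so that $P\le0$, and rescale so that $R=1$. Now $H\to0$. Lemma~\ref{lem:escape}, applied backwards for every $\eta$, shows that $\limsup h_2\le0$. Along a subsequence, the data thus converge to those of a limit solution with
$$
x=0,\qquad y=1,\qquad \dot y\le0,\qquad h_1=-m_2h_2/m_1\ge0 .
$$
Its inner planet moves out and its outer planet moves in. They meet at some $X\in(0,1)$ with $v_1\ge\sqrt{2/X}$ and $v_2\le0$. By \eqref{eq:bounce},
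$$
v_2'\ge 2m_1\sqrt{2/X}>\sqrt{2/X}.
$$
Shortly afterwards we have $x<y$, $\dot y>0$ and $h_2>0$. By Lemma~\ref{lem:conv}, the solutions far enough along the sequence then satisfy the hypotheses of Lemma~\ref{lem:escape} with a fixed $\eta$. They have only one planetary collision after the given point, a contradiction.
\end{proof}

We call a step \emph{admissible} if both its endpoints lie in $\cA$.

\subsection{Dynamics in the horn}

Let $L_0$ be large and $\mu$ small. If $R\ge L_0$ and $x\le1$, then $h_2\ge-M/L_0$. The energy relation then gives
$$
x\le\frac{1+\mu m_1}{|h_1|}\le m_1+O(L_0^{-1}+\mu)<1 .
$$
So the inequality $x<1$ persists as long as $R\ge L_0$. We call the region $\{R\ge L_0,\ x\le 1\}$ the \emph{horn}. Since $R$ is concave there, \eqref{eq:errors} shows that during one visit to the horn
\begin{equation}\label{eq:horn}
|h_2(t)-h_2(t')|\le C\mu\,\min\{R(t),R(t')\}^{-2}.
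\end{equation}

\begin{lemma}\label{lem:horn}
Put $R=\eps^{-2}\hat R$ and $P=\eps\hat P$, where $\frac12\le\hat R\le2$ and $|\hat P|\le3$. For small $\eps$ and $\mu$, the step from $(R,P)$ exists, has no planetary collision, and lasts a time close to $\tau=2\pi(m_1/2)^{3/2}$. In these coordinates,
$$
T(\hat R,\hat P)=(\hat R,\hat P)+\eps^3G(\hat R,\hat P,\eps,\mu),
$$
where $G$ is smooth up to $\eps=\mu=0$ and $G(\hat R,\hat P,0,0)=\tau\,(\hat P,-\hat R^{-2})$.
\end{lemma}

\begin{proof}
By \eqref{eq:xR}, the time derivatives of $\hat R$ and $\hat P$ are $\eps^3\hat P$ and
$$
-\eps^3M\Big((1-\beta)\big(\hat R+\eps^2\beta x\big)^{-2}+\beta\big(\hat R-\eps^2(1-\beta)x\big)^{-2}\Big).
$$
Also $\ddot x=-(1+\mu m_1)x^{-2}+f$, where $f=O(\eps^4)$ is analytic in $x,\hat R,\eps,\mu$. The Levi-Civita substitution $x=u^2$, $dt=x\,d\sigma$ turns this equation into
$$
u''=\tfrac12h_1u+\tfrac12u^3f,\qquad h_1'=2uu'f .
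$$
The whole system is now analytic, and so are its initial data. For $\eps=\mu=0$ we have $h_1=-1/m_1$, and $u$ returns transversally to $0$ after physical time $\tau$. The lemma follows from the implicit function theorem.
\end{proof}

\subsection{Invariant cones}

We first describe the steps of the limit system. Let $\cD_L$ be the set of $z\in\cA$ with $R(z)\le L$ such that $T_0z$ is defined and $R(T_0z)\ge\delta$.

\begin{lemma}\label{lem:steps}
The set $\cD_L$ is compact, its steps contain at most one planetary collision, and $T_\mu\to T_0$ in $C^1$ near $\cD_L$. For small $\mu$, any given neighborhood of $\cD_L$ contains all points with $R\le L$ at which an admissible step of $T_\mu$ starts.
\end{lemma}

\begin{proof}
Follow the limit solution from any $z\in\Sigma$. In free flight $\ddot s=x^{-2}-y^{-2}>0$, so the planets collide at most once before $x$ returns to $0$. They do so with $v_1\neq v_2$, because two Kepler solutions with the same position and velocity coincide. The inner planet does return. Otherwise both planets would go to infinity, and $h_1,h_2\ge0$ would contradict $H=-1$.

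If $y>0$ at the return, Lemma~\ref{lem:conv} applies at $z$. If not, the solution ends in triple collision, and shortly before that $Z$ is arbitrarily small with $\dot Z<0$. The same is true for nearby data and small $\mu\ge0$. By \eqref{eq:concave}, $Z$ then keeps decreasing until the next solar collision, where $Z=m_2R$. So $R(T_\mu z')$, when defined, tends to $0$ as $(z',\mu)\to(z,0)$. All claims now follow from the compactness of $\cA\cap\{R\le L\}$.
\end{proof}

For $\frac12<\theta\le1$, define a quadratic form on the tangent vectors of $\Sigma$ by
\begin{equation}\label{eq:Q}
Q=dR\,dP+\theta R^2P\,dP^2=R^2\,dP\,dq,\qquad q:=\frac{\theta P^2}2-\frac1R .
\end{equation}
The case $\theta=1$ is Wojtkowski's form \cite{W1,W2}. It can remain constant along steps without planetary collision, so we need $\theta<1$ to survive the perturbation.

\begin{lemma}\label{lem:mono}
There is $\theta\in(\frac12,1)$ such that $T_0^*Q-Q$ is positive definite on every $\cD_L$.
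\end{lemma}

\begin{proof}
Write $x_1=x$, $x_2=y$ and $v_i=\dot x_i$. For a variation of a limit solution within the energy level, put
$$
\varphi_i=-x_i^2\,\delta v_i,\qquad \varphi=\varphi_2-\varphi_1,\qquad e=\delta h_2=-\frac{m_1}{m_2}\,\delta h_1,
$$
where $\delta h_i=v_i\,\delta v_i+\delta x_i/x_i^2$. A shift of time changes $\varphi_1$ and $\varphi_2$ by the same amount, so it changes neither $\varphi$ nor $e$. In free flight $\dot e=0$ and $\dot\varphi_i=-2x_i\,\delta h_i$. Hence
\begin{equation}\label{eq:twist}
\dot\varphi=-\kappa e,\qquad \kappa:=2y+2xm_2/m_1\in(0,4y].
\end{equation}
If the time of a solar collision is kept fixed, then $\varphi_1\to0$ at that collision. So on $\Sigma$ we have $\varphi=-R^2\,\delta P$ and $e=P\,\delta P+\delta R/R^2$. Consequently,
$$
Q=-\varphi e-b\varphi^2,\qquad b:=(1-\theta)\,v_2/y^2 .
$$

\emph{Steps without planetary collision.} We have $-\dot b=(1-\theta)(y^{-4}+2v_2^2y^{-3})$. For $\frac12<\theta<1$ we also have $\kappa b^2\le2(1-\theta)v_2^2y^{-3}$. By \eqref{eq:twist},
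$$
\frac{d}{dt}\big(-\varphi e-b\varphi^2\big)=\kappa(e+b\varphi)^2-(\dot b+\kappa b^2)\varphi^2
\ge\kappa(e+b\varphi)^2+(1-\theta)\frac{\varphi^2}{y^4}.
$$
This is positive definite, so the claim holds on these steps for every such $\theta$.

\emph{Steps with a planetary collision.} First take $\theta=1$. In free flight, $-\varphi e$ grows at rate $\kappa e^2$. Let the collision take place at $X$, and shift time so that $\delta x_1=\delta x_2=\delta X$. Put $u=v_1-v_2$ and $w=m_1v_1+m_2v_2$. Then
\begin{align*}
-m_2\varphi e&=\delta X\,\delta w+X^2\sum_i m_iv_i\,\delta v_i^2\\
&=\delta X\,\delta w+X^2\Big(w\,\delta w^2+m_1m_2\big(w\,\delta u^2+2u\,\delta u\,\delta w-(m_1-m_2)u\,\delta u^2\big)\Big).
\end{align*}
The collision reverses $u$ and $\delta u$, and preserves the other quantities in the last line. Before the collision $u>0$ and $\varphi=X^2\delta u$. So $-\varphi e$ jumps by
$$
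2m_1(m_1-m_2)\,u\,\varphi^2/X^2\ge0 .
$$
If the total gain over the step vanishes, then $e=\varphi=0$ just before the collision, and the tangent vector is zero. Thus $T_0^*Q-Q$ is positive definite for $\theta=1$. By Lemmas~\ref{lem:horn} and~\ref{lem:steps}, the steps of this kind form a compact set that does not depend on $L$ once $L$ is large. So the same holds for $\theta$ slightly smaller than $1$.
\end{proof}

Fix this $\theta$. From now on, lengths in $\Sigma$ refer to the metric $g$ below, whose area form is $dR\,dP$. We also introduce a weight $\omega$:
$$
g=R^{-3/2}dR^2+R^{3/2}dP^2,\qquad \omega=R^{-3/2}.
$$
Wherever $RP^2$ is bounded, $|Q(v)|\le C\|v\|^2$. The horizontal lines $P=\text{const}$ are geodesics, and $Q$ vanishes on them.

\begin{prop}\label{prop:cones}
There is $L>L_0+1$ such that the following holds for all small $\mu>0$. For some $\rho_0>0$, the map $T$ is defined and smooth on the $\rho_0$-neighborhood $\cU$ of the starting points of admissible steps. On $\cU$:
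\begin{itemize}
\item[(i)] The duration of a step is $\approx1$. Its number of planetary collisions is locally constant and at most one, and the steps with such a collision stay in a bounded region.
\item[(ii)] $Q(DTv)-Q(v)\ge c\,\omega\|v\|^2$ for all tangent vectors $v$.
\item[(iii)] The tensor $T^*g-g$ and its first covariant derivative have norm at most $C\omega$.
\end{itemize}
\end{prop}

\begin{proof}
Near a point of $\cA$ with large $R$, use the coordinates of Lemma~\ref{lem:horn} with $\eps=R^{-1/2}$, so that $\omega\approx\eps^3$. We have $Q=\eps^{-1}\hat Q$ and $g=\eps^{-1}\hat g$, where $\hat Q$ and $\hat g$ are given by the same formulas in $(\hat R,\hat P)$. The Lie derivative of $\hat Q$ along the vector field $(\hat P,-\hat R^{-2})$ is
$$
\hat Q'=(1-\theta)(1+2\theta\hat R\hat P^2)\,d\hat P^2+2\hat R^{-3}\big(d\hat R+\theta\hat R^2\hat P\,d\hat P\big)^2,
$$
which is positive definite. Lemma~\ref{lem:horn} gives
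$$
T^*\hat Q-\hat Q=\eps^3\big(\tau\hat Q'+O(\eps+\mu)\big),\qquad \|T^*\hat g-\hat g\|_{C^1}=O(\eps^3).
$$
Multiplying the metric by $\eps^{-1}\ge1$ does not increase the norms in (iii), and it makes balls of a given radius smaller. This proves the proposition near all points with $R\ge L$, for $L$ large and $\mu$ small.

With $L$ fixed, Lemmas~\ref{lem:steps} and~\ref{lem:mono} give (i) and (ii) near the remaining points, for smaller $\mu$. There (iii) holds by compactness.
\end{proof}

Fix such a $\mu$, small enough that also $M\theta<1$. We call $\{Q\ge0\}$ the \emph{cone}. By (ii), $DT$ maps the cone into its interior.

\subsection{Distortion control}

Suppose that $z,\dots,T^{n-1}z\in\cU$, and put $\Omega=\sum_{j<n}\omega(T^jz)$. Then
\begin{equation}\label{eq:exp}
\|DT^nv\|\ge c\,e^{c\Omega}\|v\|\qquad\text{for all $v$ in the cone at $z$.}
\end{equation}
Indeed, by (iii) and area preservation, one step changes norms by a factor $e^{O(\omega)}$. So the norms remain comparable to $\|v\|$ until the sum of the weights first exceeds $1$. By (ii), at that moment $Q\ge c\|v\|^2$. Each later step multiplies $Q$ by at least $1+c\omega$, and \eqref{eq:exp} follows.

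\begin{prop}\label{prop:dist}
There are $\rho,K_0>0$ with the following property. If the first $n$ steps of $z$ are admissible, then there is a horizontal interval $I\ni z$, of length at most $C\rho$, such that:
\begin{itemize}
\item $T^jI\subset\cU$ for $0\le j<n$;
\item $T^nI$ is tangent to the cone, has geodesic curvature at most $K_0$, and has length $\rho$ on each side of $T^nz$;
\item the derivative of $T^n$ along $I$ varies by at most a factor $C$.
\end{itemize}
\end{prop}

\begin{proof}
Put $\omega_j=\omega(T^jz)$ and $\Omega_j=\sum_{j\le i<n}\omega_i$. We may assume that $\omega$ varies by a bounded factor on the ball of radius $\rho_0$ around each $T^jz$. As long as the images of $I$ stay in these balls, \eqref{eq:exp} gives
$$
|T^jI|\le Ce^{-c\Omega_j}|T^nI| .
$$
If $\rho$ is small, we can therefore enlarge each side of $I$ until its last image has length $\rho$.

Let $K_j$ be the geodesic curvature of $T^jI$, and let $J_j$ be the expansion of $T$ along this curve. The metrics $g$ and $T^*g$ have the same area form, and by (iii) their connections differ by $O(\omega_j)$. Hence, at corresponding points,
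$$
|K_{j+1}|\le\big(|K_j|+C\omega_j\big)J_j^{-3}.
$$
The curvature of $I$ is zero. By \eqref{eq:exp}, the curvature of $T^mI$ is thus at most
$$
C\sum_{j<m}\omega_j\,e^{-c(\Omega_j-\Omega_m)}\le C\int_0^\infty e^{-cu}\,du=:K_0 .
$$
Using (iii) again, the derivative of $\log J_j$ with respect to arc-length on $T^jI$ is at most $C\omega_j(1+K_0)$. So $\sum_j\log J_j$ varies over $I$ by at most $C\rho\sum_j\omega_je^{-c\Omega_j}\le C$.
\end{proof}

\subsection{Exponential tails}

Let $\Lambda_n$ be the set of points whose first $n$ steps are admissible, and let $\Lambda=\bigcap_n\Lambda_n$. These sets are closed, because $\cA$ is closed and $T$ is continuous on $\cU$.

\begin{lemma}\label{lem:noarc}
The set $\Lambda$ contains no $C^1$ arc tangent to the cone.
\end{lemma}

\begin{proof}
Suppose that $\Gamma$ is such an arc. Replacing it by $T\Gamma$, we may assume that $Q>0$ along it. By \eqref{eq:Q}, the functions $P$ and $q$ are strictly monotone, in the same direction, along each $T^n\Gamma$. The Cauchy--Schwarz inequality bounds the \emph{$Q$-length} of a subarc in terms of the increments of $P$ and $q$:
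\begin{equation}\label{eq:CS}
\int\sqrt Q\le(\max R)\sqrt{\Delta P\,\Delta q}.
\end{equation}
Let $\Gamma'$ be a non-trivial compact subarc of the interior of $\Gamma$. Both components of $\Gamma\setminus\Gamma'$ have $Q$-length at least some $\rho'>0$. By (ii), so do all their images.

We claim that $R$ is bounded on $\bigcup_nT^n\Gamma'$. If not, then for arbitrarily large $r$ some orbit from $\Gamma'$ climbs from $R<r$ to $R>r^2$. On its way up it passes a point $z\in T^n\Gamma'$ with $r\le R\le r+1$ and $P>0$. By \eqref{eq:horn}, $h_2(z)\ge-Cr^{-2}$, and so $P(z)\approx r^{-1/2}$.

On the other hand, every point of $\Lambda$ with $P>0$ and $R\ge r/2$ has $h_2\le Cr^{-2}$. Otherwise \eqref{eq:horn} would keep $h_2$ above a positive constant, and $RP^2\ge2Rh_2$ would eventually exceed $4$.

Now follow $T^n\Gamma$ from $z$ in the direction in which $P$ and $q$ increase. We have
$$
h_2=Mq+\tfrac12(1-M\theta)P^2,\qquad M\theta<1 .
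$$
So the increments of $q$ and of $P^2$ are $O(r^{-2})$ as long as $R\ge r/2$. The increment of $1/R$ is then $O(r^{-2})$ too, which shows that $R$ stays in $[r/2,2r]$ up to the end of the arc. Thus $\Delta q=O(r^{-2})$ and $\Delta P=O(r^{-3/2})$. By \eqref{eq:CS} we get $\rho'\le Cr^{-3/4}$, which is false for large $r$. This proves the claim.

The arcs $T^n\Gamma'$ therefore lie in a compact subset of $\cA$. Their $Q$-lengths grow exponentially by (ii), and they are bounded by \eqref{eq:CS}. This is a contradiction.
\end{proof}

For $z\in\Sigma$, let $N(z)\in\{0,1,\dots,\infty\}$ be the number of planetary collisions in the initial string of admissible steps of $z$.

\begin{theorem}\label{thm:map}
There are $C>0$ and $\lambda\in(0,1)$ such that every horizontal segment $W$ of length at most $1$ satisfies
$$
\big|\{z\in W:\ N(z)\ge k\}\big|\le C\lambda^k\qquad\text{for all }k\ge 1 .
$$
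In particular, $\{N=\infty\}$ has zero area.
\end{theorem}

\begin{proof}
Let $S_k=\{z\in W:N(z)\ge k\}$. For $z\in S_k$, let $n_k(z)$ be the number of steps up to and including the one that contains the $k$-th planetary collision. Let $I_k(z)$ be the interval of Proposition~\ref{prop:dist} for $n=n_k(z)$, and put $U_k=\bigcup_{z\in S_k}I_k(z)$. Then $|U_k|\le C$.

By (i), the curves $T^{n_k(z)}I_k(z)$ are centered in a fixed compact set. They have length $2\rho$ and bounded curvature, so they form a relatively compact family in the $C^1$ topology. By Lemma~\ref{lem:noarc}, every curve in the closure of this family meets the open set $\Sigma\setminus\Lambda_n$ for some $n$. By compactness there is $n_0$ such that every curve of the family has a subarc of length $c$ outside $\Lambda_{n_0}$. Bounded distortion then gives an interval
$$
J(z)\subset I_k(z),\qquad |J(z)|\ge c|I_k(z)|,
$$
which is disjoint from $S_{k+m}$ for all $m>n_0$.

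Suppose that $I_{k+m}(z')$ meets $I_k(z)$. By (i), the orbit of a common point has its planetary collisions in the same steps as both $z$ and $z'$, so $n_k(z')=n_k(z)$. Each step with a planetary collision has $\omega\ge c$. Comparing derivatives at the common point and using \eqref{eq:exp}, we find
$$
|I_{k+m}(z')|\le Ce^{-cm}|I_k(z)| .
$$
Fix $m>n_0$ large. Taking $z=z'$ shows that $U_{k+m}\subset U_k$. For general $z$, the same inequality shows that the middle third of $J(z)$ is disjoint from $U_{k+m}$.

By Vitali's covering lemma, there are disjoint intervals $I_k(z_i)$ of total length at least $|U_k|/5$. Removing the middle thirds of the $J(z_i)$ gives $|U_{k+m}|\le(1-c)|U_k|$. Since $S_k\subset U_k$, the estimate follows. The last statement is a consequence of Fubini's theorem.
\end{proof}

\section{The flow}\label{sec:flow}

\subsection{Bounded, oscillatory and non-wandering motions}

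We prove parts (a) and (c) of Theorem~\ref{thm:main}. Consider a solution defined for all $t\ge0$. If it has finitely many planetary collisions, then eventually $R>0$ and $\ddot R\le-R^{-2}$ for all time, which forces $R\to\infty$. If it has finitely many solar collisions, then $Z\to\infty$ for the same reason. In both cases it escapes.

A bounded or oscillatory solution therefore has infinitely many collisions of both kinds. By Lemma~\ref{lem:confine}, all its solar collisions after the second planetary one lie in $\cA$. So it meets $\Sigma$ in the set $\{N=\infty\}$. This set has zero area, and hence the orbits through it have zero Liouville measure. This proves (a).

Suppose that the non-wandering set contains a non-empty open set. By Baire's theorem, recurrent points are dense in that open set. A recurrent solution does not escape, and each of its solar collisions is a limit of later ones. All of them therefore lie in the closed set $\cA$. It follows that $\Lambda$ is dense in some open subset of $\Sigma$. Being closed, $\Lambda$ then contains a horizontal segment, contrary to Lemma~\ref{lem:noarc}.

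Finally, all steps of a periodic solution are admissible. By \eqref{eq:exp}, the derivative of $T$ over one period has spectral radius greater than $1$. Its determinant is $1$, so the solution is hyperbolic. This proves (c).

\subsection{The tail of the lifetime}

The \emph{core} $\cC=\cA\cap\{R\le L\}$ is compact. For $z\in\cC$, define the \emph{lifetime} $\ell(z)$ as the physical time of the last visit to $\cC$ during the initial string of admissible steps of $z$. By Lemma~\ref{lem:confine}, a solution that leaves $\cA$ after two or more planetary collisions has at most one further planetary collision.

\begin{theorem}\label{thm:flow}
We have $\area\{z\in\cC:\ \ell(z)>t\}\approx t^{-2/3}$ as $t\to\infty$.
\end{theorem}

\begin{proof}
For large $r$ and $a>0$, consider the strip
$$
B_a(r)=\{R\ge r,\ 0\le P\le aR^{-2}\},
$$
which has area $a/r$. By Lemma~\ref{lem:horn}, one step in the horn decreases $P$ by an amount $\approx R^{-2}$.

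\emph{Lower bound.} If $a$ is small, an excursion into the horn visits $B_a(r)$ at most once. Points of $B_a(r)$ have $h_2<0$. By \eqref{eq:horn}, their orbits stay in $\cA$ until they reach $\cC$, in both time directions. Since $|\dot R|\le CR^{-1/2}$, this takes a time at least $cr^{3/2}$. The first backward visits to $\cC$ thus form a set of area $a/r$ on which $\ell\ge cr^{3/2}$.

\emph{Upper bound.} The planetary collisions cut $[0,\ell(z)]$ into consecutive intervals, of lengths $t_0(z),t_1(z),\dots$. Put $t_k=0$ if there is no $k$-th interval. We claim that
\begin{equation}\label{eq:tk}
\area\{z\in\cC:\ t_k(z)>t\}\le C\lambda^kt^{-2/3}\qquad\text{for all }t>0,\ k\ge0 .
\end{equation}
For bounded $t$ this follows from Theorem~\ref{thm:map}, because $t_k>0$ implies $N\ge k$.

Let $t$ be large and $t_k(z)>t$. At both ends of the $k$-th interval $R$ is bounded. By \eqref{eq:concave}, we have $t_k^2\le8(\max R)^3$ on this interval. So the last solar collision $z'$ before the maximum lies in $B_a(r)$, with $r=ct^{2/3}$ and a fixed large $a$. The time reversal of $z'$ has $N\ge k$.

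Cover the time reversal of $B_a(r)$ by the rectangles
$$
[2^jr,2^{j+1}r]\times[-a(2^jr)^{-2},0],\qquad j\ge0 .
$$
Their horizontal sections split into segments of length between $\frac12$ and $1$. By Theorem~\ref{thm:map} and Fubini's theorem, the set of possible points $z'$ has area at most $C\lambda^k/r$.

The map $z\mapsto z'$ is piecewise an iterate of $T$, so it preserves area locally. Its multiplicity is bounded. Indeed, by \eqref{eq:concave} and (i), a solution visits $\cC$ a bounded number of times between two consecutive planetary collisions. This proves \eqref{eq:tk}.

If $\ell>t$, then $t_k>t/(2(k+1)^2)$ for some $k$. Summing \eqref{eq:tk} gives
$$
\area\{\ell>t\}\le Ct^{-2/3}\sum_{k\ge0}(k+1)^{4/3}\lambda^k ,
$$
and the series converges.
\end{proof}

\subsection{Existence of oscillatory motions}

It remains to prove Theorem~\ref{thm:main}(b), for which we may decrease $\mu_0$. We use nested intervals, as in \cite{Sit,Moser}. Describe the crossings of $\{R=L\}$ in the horn by $h_2$ and by the mean anomaly $\vartheta$ of the osculating inner orbit. This angle passes a multiple of $2\pi$ exactly at the solar collisions.

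In the limit system, let the outer planet come in with $h_2=0$, so that $h_1=-1/m_1$. Let it meet the outgoing inner planet at $X\in(0,m_1)$. There is no earlier planetary collision, because the inner planet has lower energy and cannot catch up with the outer one in reversed time. The phase $\vartheta$ at entry is a continuous and strictly monotone function of $X$. With $v=\sqrt{2/X}$, we have $v_1=v\sqrt{1-X/m_1}$ and $v_2=-v$. By \eqref{eq:bounce},
$$
v_2'-v=2v\Big(m_1\sqrt{1-X/m_1}-m_2\Big).
$$
Since $m_1>m_2$, this changes sign at some $X_*\in(0,m_1)$. For $X$ near $X_*$ the outgoing energy is close to zero, and the outer planet goes back to $R=L$ without another planetary collision.

By Lemma~\ref{lem:conv}, there are an interval $\Theta$ of phases and $\eta>0$ with the following property for small $\mu$. Solutions that enter with $\vartheta\in\Theta$ and $|h_2|\le\eta$ cross $R=L$ outwards again, and do so continuously in the data. They leave with $h_2>\eta$ if $\vartheta$ is one endpoint of $\Theta$, and with $h_2<-\eta$ if it is the other. By \eqref{eq:horn}, the former escape and the latter return to $R=L$.

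Call a path of outgoing crossings \emph{mixed} if one of its endpoints returns and the other does not. We have just seen that mixed paths exist. Follow a mixed path from its returning endpoint up to the first point that does not return. As we approach that point, the height of the excursion and the number of solar collisions in it tend to infinity. So on return $|h_2|\le\eta$, by \eqref{eq:horn}, and the continuous lift of $\vartheta$ tends to infinity.

The path therefore has two disjoint compact subpaths on which the excursions are as high as we like, and on which the phase at return runs through $\Theta$ from one end to the other. The next outgoing crossings of each subpath form a mixed path again. Repeat the construction, with heights at least $n$ at the $n$-th stage. Each of the uncountably many resulting nested sequences of subpaths contains a point with $\liminf y<\limsup y=\infty$. Since a solution crosses $R=L$ only countably often, we obtain uncountably many oscillatory solutions. This completes the proof of Theorem~\ref{thm:main}.

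\end{document}
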